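\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{Main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\def\Fp{\mathbb{F}_p}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\bG{\mathbf{G}}
\def\bS{\mathbf{S}}
\def\bV{\mathbf{V}}
\def\ab{\mathrm{ab}}

\begin{document}

\title[Closed contraction groups in higher rank]{Closed Contraction Groups Characterize Simple Algebraic Groups of Higher Rank}
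\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The contraction groups in a simple algebraic group over a local field are closed. The converse is proved here in higher rank. Let $G$ be a compactly generated, topologically simple, totally disconnected, locally compact group whose contraction groups are closed and which has an abelian subgroup of flat-rank two. Then $G$ is a simple algebraic group over a local field. No linearity, growth condition or action on a building is assumed, and all characteristics are covered.
\end{abstract}

\maketitle

\section{Introduction}

The scale and tidy subgroups, introduced by Willis in \cite{W94}, stand in for the eigenvalues and eigenspaces of an automorphism of a totally disconnected, locally compact group. The comparison with linear algebra has been carried a long way. Commuting automorphisms have a common tidy subgroup and a system of roots \cite{W04}, and every endomorphism has parabolic and Levi subgroups \cite{W15}. The present paper is concerned with when these objects really do come from an algebraic group.

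There is one evident obstruction. The \emph{nub} of an automorphism is the intersection of its tidy subgroups. It is trivial exactly when the contraction group of the automorphism is closed \cite{BW}, and this is so for every element of an algebraic group over a local field. In contrast, non-closed contraction groups occur in complete Kac--Moody groups of indefinite type \cite{BRR,Mar}, and in every non-discrete compactly generated simple group having a non-trivial centralizer lattice \cite{CRW}. One is led to ask whether closedness of contraction groups singles out the algebraic groups among the simple ones.

It is shown here that it does, as soon as the group has two commuting elements whose roots are independent. The local field is not part of the data, and has to be constructed from the commutation relations between contraction groups.

The closest earlier result is that of Caprace and De Medts \cite{CDM}, who recognize $p$-adic groups of rank one among boundary-transitive groups of tree automorphisms by their closed, torsion-free contraction groups. Other recognition theorems assume a linear open subgroup \cite{CS} or a suitable action on a CAT(0) space \cite{CM}. In the absence of such structure the chief difficulty lies in positive characteristic. Torsion contraction groups, even nilpotent ones, are far more numerous than unipotent algebraic groups \cite{GW3}, and $\Fp((t))$ has a great many continuous additive endomorphisms that are not linear.

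The proof relies on the theory of contraction groups developed in \cite{BW,GW1,GW2}, and concludes by appealing to Pink's theorems on compact linear groups \cite{Pink}. Two classical ideas are adapted. One is the use of representative functions to manufacture coordinates, as in \cite{HM}. The other is the construction of an algebraic group from a birational group law on a big cell, as in \cite{Weil,BT}. That commuting automorphisms of an abelian group give rise to local fields is familiar from algebraic dynamics, see \cite{EL}.

The question is not answered here for groups of rank one, or for groups all of whose flat subgroups of higher rank are non-abelian. Example~\ref{ex:rankone} shows where the argument needs two independent roots.

\section{The main theorem and a plan of its proof}
\label{sec:plan}

From now on $G$ is a second countable, totally disconnected, locally compact group. For $c\in\Aut(G)$, the \emph{contraction group} and the \emph{Levi subgroup} of $c$ are
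\begin{align*}
\con(c)&=\{x\in G\mid c^n(x)\to 1\text{ as }n\to\infty\},\\
\lev(c)&=\{x\in G\mid \{c^n(x)\}_{n\in\ZZ}\text{ has compact closure}\}.
\end{align*}
Elements of $G$ are identified with inner automorphisms. A group $A\cong\ZZ^2$ of automorphisms has \emph{flat-rank two}, in the sense of \cite{W04}, if no element of $A$ other than the identity stabilizes a compact open subgroup. Equivalently, the scale satisfies $s(c)s(c^{-1})>1$ for every $c\neq1$ in $A$.

Let $\mathscr S$ be the class of non-discrete, compactly generated, topologically simple, totally disconnected, locally compact groups. Its members are second countable.

\begin{Main}[Higher Rank Rigidity]
The following are equivalent for $G$ in $\mathscr S$.
\begin{enumerate}
\item The contraction group of every element of $G$ is closed, and $G$ has a subgroup $A\cong\ZZ^2$ of flat-rank two.
\item $G$ is isomorphic to the quotient of $\bS(E)$ by its centre, where $E$ is a non-archimedean local field and $\bS$ is an absolutely simple, simply connected algebraic $E$-group of $E$-rank at least two.
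\end{enumerate}
\end{Main}

This will be deduced from a local theorem that needs neither simplicity nor compact generation. A subgroup is \emph{locally normal} if its normalizer is open.

\begin{definition}
A non-discrete group $G$ is \emph{locally prime} if every non-trivial compact locally normal subgroup has trivial centralizer.
\end{definition}

In a locally prime group, a non-trivial compact locally normal subgroup is infinite and is not solvable. Any two of them meet non-trivially, because otherwise they would have commuting open subgroups. For groups in $\mathscr S$, being locally prime amounts to having trivial centralizer lattice.

\begin{theorem}
\label{thm:local}
Let $G$ be locally prime. Suppose that $A\cong\ZZ^2$ is a group of automorphisms of $G$ of flat-rank two, and that $\con(c)$ is closed for every $c\in A$. Then $G$ has a compact locally normal subgroup that is isomorphic to an open subgroup of $\bS(E)$, for some absolutely simple, simply connected group $\bS$ over a non-archimedean local field $E$.
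\end{theorem}

Here is the plan. Section~\ref{sec:roots} factors a neighbourhood of the identity into root subgroups and a compact subgroup $M$. Section~\ref{sec:forms} shows that an equivariant biadditive form on subgroups belonging to two independent roots has finite rank, and proves a converse. It is deduced in Section~\ref{sec:levi} that the group generated by two opposite root subgroups acts locally finitely on the representative functions of the other root subgroups. The coefficients of such actions serve as coordinates. In Section~\ref{sec:rational} multiplication is shown to be rational in these coordinates, so that Weil's theorem yields a homomorphism to an algebraic group. Repeating the construction inside the kernel shows, in Section~\ref{sec:kernel}, that the kernel is solvable and therefore trivial. Both theorems are then proved in Section~\ref{sec:end}.

\emph{Throughout Sections~\ref{sec:roots}--\ref{sec:kernel}, $A\cong\ZZ^2$ is a group of automorphisms of $G$ of flat-rank two, all of whose contraction groups are closed.} Commutators are $[x,y]=xyx^{-1}y^{-1}$. Commutator subgroups are always understood to be closed, and $B^{\ab}=B/[B,B]$.

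\section{Root subgroups}
\label{sec:roots}

The following facts about a single automorphism are taken from \cite{BW,BGT}.

\begin{theorem}
\label{thm:cell}
Let $c\in\Aut(G)$ have closed contraction group. Then $\con(c^{-1})$ and $\lev(c)$ are closed, and $\lev(c)$ normalizes $\con(c^{\pm1})$. The group $\lev(c)$ has arbitrarily small $c$-stable compact open subgroups. The product map
$$\con(c)\times\lev(c)\times\con(c^{-1})\to G$$
is a homeomorphism onto an open set.
\end{theorem}

The theorem applies equally to each closed $c$-stable subgroup of $G$.

\begin{lemma}
\label{lem:chain}
For $c\in A$, chains of closed $c$-stable subgroups of $\con(c)$ have bounded length.
\end{lemma}
\begin{proof}
There is a compact open $V\leq\con(c)$ such that the groups $c^n(V)$ decrease and form a base at the identity. Suppose that $X'\leq X$ are closed and $c$-stable and that $[V\cap X':c(V)\cap X']=[V\cap X:c(V)\cap X]$. Then $V\cap X\subseteq X'(c^n(V)\cap X)$ for $n=1$, and hence for all $n$. Therefore $X'=X$. As these indices are at most $[V:c(V)]$, the claim follows.
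\end{proof}

For each surjective homomorphism $\rho:A\to\ZZ$ put
$$N_\rho=\bigcap\{\con(c)\mid \rho(c)>0\}.$$
Call $\rho$ a \emph{root} if $N_\rho$ or $N_{-\rho}$ is non-trivial. The roots are cyclically ordered, being vectors in a plane. The next result is a form of the decomposition in \cite{W04}, and a short proof is available under the present hypotheses.

\begin{proposition}
\label{prop:roots}
\begin{enumerate}
\item There are finitely many roots and they do not lie on one line. If $\rho(a)=0$, then $N_\rho\leq\lev(a)$.
\item A closed $A$-stable subgroup $B$ of $\con(c)$, $c\in A$, is homeomorphically the product, in order, of the groups $B_\rho=B\cap N_\rho$ with $\rho(c)>0$. If $B_\rho$ is the first or the last non-trivial factor, then the remaining factors form a normal subgroup of $B$.
\item Let $g\in A$ be annihilated by no root. Then $\lev(g)$ has an $A$-stable compact open subgroup $M$, and $M$ normalizes each $N_\rho$.
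\end{enumerate}
\end{proposition}
\begin{proof}
For $B$ as in (2) and $c'\in A$ we have
\begin{equation}
\label{eq:split}
B=(B\cap\con(c'))\,(B\cap\lev(c'))\,(B\cap\con(c'^{-1})),
\end{equation}
because the right side is a $c$-stable neighbourhood of the identity in $B$. Call $B\neq1$ \emph{pure} if it equals one of the three factors for every $c'$. By Lemma~\ref{lem:chain}, every $B$ is a product of pure subgroups. When $B$ is pure, the module of $c'^{-1}$ on $B$ is, in the three respective cases, an integer greater than $1$, equal to $1$, or the reciprocal of an integer greater than $1$. The modules thus form an infinite cyclic group. Hence there is a root $\rho$ such that the three cases are $\rho(c')>0$, $\rho(c')=0$ and $\rho(c')<0$.

The pure subgroups of $N_\rho$ all have root $\rho$, and so $N_\rho\leq\lev(a)$ when $\rho(a)=0$. Also, $\con(c)\cap\con(c')$ is generated by those $N_\rho$ with $\rho$ positive at $c$ and $c'$, and it meets the others trivially. Lemma~\ref{lem:chain} now shows that there are finitely many roots. If all roots vanished at some $a\neq1$, then $\con(a^{\pm1})$ would be trivial and $a$ would stabilize a compact open subgroup. This proves (1).

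For (2), apply \eqref{eq:split} with an element $c'$ at which the first, or the last, root of $B$ vanishes and the others are positive, and use induction.

For (3), note that $\lev(g)\cap\con(c)$ has no pure subgroup and so is trivial for each $c\in A$. Hence $\lev(g)$ has arbitrarily small $c$-stable compact open subgroups. Let $a,b$ generate $A$ and let $V$ be an $a$-stable one. Then $M=\bigcap_{n\in\ZZ} b^n(V)$ is open in $\lev(g)$ and $A$-stable. It lies in every $\lev(c)$ and so normalizes every $\con(c)$.
\end{proof}

Fix $g$ and $M$. Number the roots cyclically as $\rho_1,\dots,\rho_{2r}$, with $\rho_1,\dots,\rho_r$ positive at $g$ and $\rho_{i+r}=-\rho_i$. Then $N_{\rho_1}\cdots N_{\rho_{2r}}M$ is open in $G$, and its elements have unique and continuously varying \emph{components} $x_\rho\in N_\rho$ and $x_0\in M$. It follows from part (2) that
\begin{equation}
\label{eq:comm}
[N_\alpha,N_\beta]\leq\prod\{N_\delta\mid\delta\text{ strictly between }\alpha\text{ and }\beta\}\qquad(\alpha\neq\pm\beta).
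\end{equation}
If $L$ is a closed $A$-stable subgroup of $\overline{\langle N_\gamma,N_{-\gamma}\rangle}$, then $L\leq\lev(a)$ for $a\in\ker\gamma$, and Theorem~\ref{thm:cell} shows that
\begin{equation}
\label{eq:gauss}
(L\cap N_{-\gamma})(L\cap M)(L\cap N_\gamma)\ \text{ is open in }L.
\end{equation}

A \emph{section} will mean a quotient $Y=B/B'$, where $B'\trianglelefteq B$ are closed $A$-stable subgroups of some $\con(c)$. Its \emph{roots} are those $\rho$ for which $Y_\rho=B_\rho/B'_\rho$ is non-trivial. An abelian section is the direct sum of the groups $Y_\rho$. It is \emph{irreducible} under a group of operators if it is non-trivial and has no proper non-trivial closed stable subgroup.

The next lemma reduces calculations in $G$ to calculations involving two roots.

\begin{lemma}
\label{lem:rotate}
Let $T$ be a pointed space, and consider germs at the base point of continuous maps $T\to G$ that send the base point to $1$. Let $\cC_\rho$ and $\cC_0$ be groups of germs with values in $N_\rho$ and $M$ respectively. Suppose that:
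\begin{enumerate}
\item[(a)] $\cC_0$ normalizes each $\cC_\rho$;
\item[(b)] if $\alpha=\rho_i$ and $\beta=\rho_j$ with $i<j<i+r$, indices being read modulo $2r$, then $[x,y]_\delta\in\cC_\delta$ for all $x\in\cC_\alpha$, $y\in\cC_\beta$ and all roots $\delta$;
\item[(c)] $\cC_\gamma\cC_{-\gamma}\subseteq\cC_{-\gamma}\cC_0\cC_\gamma$ for each root $\gamma$.
\end{enumerate}
Then $\cC=\cC_{\rho_1}\cdots\cC_{\rho_{2r}}\cC_0$ is a group.
\end{lemma}
\begin{proof}
Write $\cC_{[i,j]}=\cC_{\rho_i}\cdots\cC_{\rho_j}$. By (b) and induction on $j-i<r$, this is a group in which $\cC_{[i+1,j]}$ and $\cC_{[i,j-1]}$ are normal. In particular, $\cC_{\rho_1}$ normalizes $\cC_{[2,r]}$ and $\cC_{[r+2,2r]}$. Hence, by (a) and (c),
$$\cC=\cC_{[2,r]}\,\cC_{\rho_1}\cC_{\rho_{r+1}}\,\cC_{[r+2,2r]}\,\cC_0\subseteq\cC_{\rho_2}\cdots\cC_{\rho_{2r}}\cC_{\rho_1}\cC_0.$$
Continuing around the circle shows that all cyclic rearrangements of the root factors give the same set. That set is therefore stable under left multiplication by each $\cC_\rho$ and by $\cC_0$.
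\end{proof}

The construction will be applied to subgroups of the $N_\rho$ as well as to the $N_\rho$ themselves.

\begin{definition}
A \emph{system} is a family $X$ of closed subgroups $X_\rho\leq N_\rho$, stable under $A$ and $M$, such that:
\begin{enumerate}
\item for $\alpha\neq\pm\beta$, the components of elements of $[X_\alpha,X_\beta]$ lie in the groups $X_\delta$;
\item the group $L_\gamma=\overline{\langle X_\gamma,X_{-\gamma}\rangle}$ satisfies $L_\gamma\cap N_\gamma=X_\gamma$ for each $\gamma$.
\end{enumerate}
Put $M_\gamma=L_\gamma\cap M$, which is normal in $M$, and
$$M_X=\prod_\gamma M_\gamma,\qquad S(X)=X_{\rho_1}\cdots X_{\rho_{2r}}M_X.$$
Denote by $B_\gamma^+$ and $B_\gamma^-$ the products of the $X_\delta$ with $\delta$ strictly on one side, or on the other side, of the line through $\gamma$.
\end{definition}

The family $N=(N_\rho)$ is a system. The $B_\gamma^\pm$ are closed subgroups stable under $L_\gamma$, $M$ and $A$. Apply Lemma~\ref{lem:rotate}, with the aid of \eqref{eq:gauss}, to all germs on $S(X)\times S(X)$ with values in $X_\rho$ and $M_X$. It shows that $xy^{-1}\in S(X)$ for $x,y\in S(X)$ near $1$. Hence \emph{$S(X)\cap U$ is a closed subgroup for every sufficiently small compact open subgroup $U$}.

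Two facts from abstract group theory will be needed. A group of automorphisms that acts trivially on the factors of a finite subnormal series is nilpotent \cite{Hall}. A subgroup generated by subnormal nilpotent subgroups is locally nilpotent, by the Hirsch--Plotkin theorem.

\begin{lemma}
\label{lem:nilp}
\begin{enumerate}
\item A closed $A$-stable subgroup of $\con(c)$ that has a dense locally nilpotent subgroup is nilpotent.
\item For any system, $[B_\gamma^\pm,L_\gamma]$ is nilpotent.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $V$ be a compact open subgroup with $c(V)\leq V$. It is pronilpotent. Its Sylow subgroups satisfy $c(V_p)\leq V_p$, and are trivial unless $p$ divides $[V:c(V)]$. The group is therefore the direct product of finitely many locally pro-$p$ contraction groups $\bigcup_nc^{-n}(V_p)$. Such groups are nilpotent by \cite{GW2}.

(2) Let $B=B_\gamma^\pm$. Deleting root subgroups one at a time, starting furthest from $\gamma$, gives a subnormal series of $B$, and $X_\gamma$ acts trivially on its factors by \eqref{eq:comm}. The image $Q$ of $X_\gamma$ in $\Aut(B)$ is thus nilpotent and is subnormal in $B\rtimes Q$. Its normal closure is locally nilpotent, and so $[B,X_\gamma]$ is nilpotent by (1). The same holds for $[B,X_{-\gamma}]$. These two normal subgroups of $B$ generate a dense subgroup of $[B,L_\gamma]$, and Fitting's theorem applies.
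\end{proof}

\section{Biadditive forms belonging to independent roots}
\label{sec:forms}

Let $k$ be one of the fields $\mathbb{Q}_p$ and $\Fp((t))$, for some prime $p$, and let $\Omega$ be an algebraic closure of $k$. A \emph{function} will mean a continuous function with values in some finite extension of $k$ in $\Omega$. A \emph{representation} will mean a continuous finite-dimensional representation over such an extension. Spans are taken over $\Omega$. A vector is \emph{finite} under a group if its orbit has finite-dimensional span, and an action is \emph{locally finite} if all vectors are finite.

For a section $Y$, let $\Hom(Y)$ be the space of functions on $Y$ that are homomorphisms to $(\Omega,+)$, and let $Y^\vee$ be the subspace of $A$-finite ones.

By \cite[Theorem~B]{GW1}, an abelian section is the product of a group of finite exponent and finitely many groups $\mathbb{Q}_q^{d}$. \emph{Hence, when $k=\mathbb{Q}_p$, the space $\Hom(Y)$ is finite-dimensional and equals $Y^\vee$.} When $k$ has characteristic $p$, homomorphisms factor through $Y/\overline{pY}$, and so it may be supposed that $Y$ has exponent $p$. If $z$ is a contracting automorphism of such a group $Y$, then $Y$ is a finite-dimensional vector space over $\Fp((z))$.

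\begin{lemma}
\label{lem:dual}
Let $k$ have characteristic $p$. Let $Y$ be an abelian section of exponent $p$, and let $z$ be a contracting automorphism of $Y$ that commutes with $A$.
\begin{enumerate}
\item For each non-zero polynomial $q$ over $\Omega$, the operator $q(z)$ on $\Hom(Y)$ is onto, and its kernel has dimension at most $(\deg q)\dim_{\Fp((z))}Y$.
\item $Y^\vee$ is the union of these kernels, and it is non-zero if $Y$ is.
\item If $Y'\to Y$ is an injective, continuous, $A$-equivariant homomorphism of sections, then $Y^\vee\to Y'^\vee$ is onto.
\end{enumerate}
\end{lemma}
\begin{proof}
Homomorphisms $\varphi$ on $\Fp((z))$ correspond to sequences $x_n=\varphi(z^n)$, $n\in\ZZ$, that tend to $0$ as $n\to+\infty$. Given such a sequence $(y_n)$ and $\lambda\neq0$, the equation $x_{n+1}-\lambda x_n=y_n$ is solved recursively from any value of $x_0$ if $|\lambda|<1$, and by $x_n=-\sum_{j\geq0}\lambda^{-j-1}y_{n+j}$ if $|\lambda|\geq1$. A solution is determined by $x_0$. This proves (1), and shows that $z-\lambda$ has non-zero kernel when $0<|\lambda|<1$.

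The kernels are finite-dimensional and $A$-stable, and so lie in $Y^\vee$. Conversely, let $c\in A$ contract $Y$. Each element of $Y^\vee$ is in the kernel of some $q(c)$, which is finite-dimensional and $z$-stable. This proves (2). For (3), use (2) and an $\Fp((c))$-linear left inverse of $Y'\to Y$.
\end{proof}

A biadditive function on $Y\times Y'$ will be called a \emph{form}. It has \emph{finite rank} if it belongs to $\Hom(Y)\otimes\Hom(Y')$. The group $A$ acts diagonally on forms. The following proposition is where the rank of $A$ is used.

\begin{proposition}
\label{prop:forms}
Let $Y$ and $Y'$ be abelian sections having single roots $\alpha$ and $\beta$, where $\alpha\neq\pm\beta$.
\begin{enumerate}
\item Every $A$-finite form on $Y\times Y'$ belongs to $Y^\vee\otimes Y'^\vee$.
\item Let $\mu:Y\times Y'\to Z$ be a continuous, $A$-equivariant, biadditive map to an abelian section, and let $\varphi\in\Hom(Z)$. If $\varphi\circ\mu$ has finite rank, then it is $A$-finite.
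\end{enumerate}
\end{proposition}
\begin{proof}
Both claims are clear when $k=\mathbb{Q}_p$. Suppose then that $k$ has characteristic $p$ and that all the sections have exponent $p$. Choose $a,b\in A$ with $\alpha(a)=0<\beta(a)$ and $\beta(b)=0<\alpha(b)$. There are compact open subgroups $V\leq Y$ and $V'\leq Y'$ with
$$aV=V,\quad bV\leq V,\qquad bV'=V',\quad aV'\leq V'.$$
The completed tensor product $T=V\widehat\otimes_{\Fp}V'$ carries commuting actions of the rings
$$R=\Fp[[a\otimes a,\,b\otimes b]]\quad\text{and}\quad R'=\Fp[[\sigma,\tau]],\quad\text{where }\sigma=1\otimes a,\ \tau=b\otimes1.$$
Both are regarded as power series rings in two variables, with maximal ideals $\mathfrak m$ and $\mathfrak m'$. Since $(a\otimes a)^i(b\otimes b)^jT=\sigma^i\tau^jT$, we have
\begin{equation}
\label{eq:ideals}
\mathfrak m^nT=\mathfrak m'^nT\quad\text{for all }n.
\end{equation}
The quotient $T/\mathfrak m'T=(V/bV)\otimes(V'/aV')$ is finite, and so $T$ is finitely generated over each ring.

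(1) An $A$-finite form $\kappa$ is annihilated by $q_1(a\otimes a)$ and $q_2(b\otimes b)$, for some polynomials with non-zero constant terms. Let $\cE$ be the space of all forms annihilated by these two operators. An element of $\cE$ is determined by its restriction to $V\times V'$, because $(ab)^{-1}$ acts on $\cE$ as a polynomial in $a\otimes a$ and $b\otimes b$. Since $T$ is finitely generated over $R$, the restriction is in turn determined by finitely many values. Thus $\cE$ is finite-dimensional. It is stable under $A\times A$, and so $\kappa$ is annihilated by a polynomial in $\tau$ and by a polynomial in $\sigma$. Now apply Lemma~\ref{lem:dual}.

(2) The image of $T$ in $Z$ is a compact subgroup of the part of $Z$ contracted by $ab$, and so is finitely generated over $\Fp[[ab]]$. It is therefore annihilated by some non-zero $f\in R$. The length of $T/(fT+\mathfrak m^nT)$ is $O(n)$. By \eqref{eq:ideals}, $T/fT$ then has dimension at most one as an $R'$-module, and is annihilated by some non-zero $P\in R'$. Hence $P$ annihilates the form $\kappa=\varphi\circ\mu$ on $V\times V'$ and, by equivariance of $\mu$, on $Y\times Y'$.

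Suppose that $\kappa\neq0$. The operators $\sigma$ and $\tau$ are invertible on forms. By Weierstrass preparation it may therefore be assumed that
$$P=\sigma^d+p_{d-1}(\tau)\sigma^{d-1}+\dots+p_0(\tau),\qquad p_j(0)=0,\quad p_0\neq0.$$
The zeros of $P$ over $\Fp((\tau))$ have absolute value strictly between $0$ and $1$, and so are transcendental over $\Fp$.

Write $\kappa=\sum_i\xi_i\otimes\eta_i$ with the $\eta_i$ linearly independent, all these functions taking values in the local field $K$. Let $D$ and $D'$ be the spaces of continuous homomorphisms from $Y$ and $Y'$ to $K$. Then $D$ is a module over the domain $\Gamma=\Fp[[\tau]]\otimes_{\Fp}K\subseteq K[[\tau]]$, and $D'$ is a module over $K[\sigma]$. The subfields $\Fp((\tau))$ and $K$ of $\Frac\Gamma$ are linearly disjoint over $\Fp$, so that no zero of $P$ is algebraic over $K$. Thus $P$ is coprime to each non-zero element of $K[\sigma]$. As $D'$ is a union of finitely generated $K[\sigma]$-modules, it follows that $P$ acts injectively on $\Frac\Gamma\otimes_KD'$, and hence on $(\Frac\Gamma\otimes_\Gamma D)\otimes_KD'$. The image of $\kappa$ in the last space is therefore zero.

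Each $\xi_i$ is consequently annihilated by a non-zero element of $\Gamma$. That element has bounded coefficients, and power series in $\tau$ with bounded coefficients act on $D$. By Weierstrass preparation over the integers of $K$, a non-zero polynomial in $\tau$ annihilates $\xi_i$. Thus $\kappa\in Y^\vee\otimes\Hom(Y')$ and, by symmetry, $\kappa\in Y^\vee\otimes Y'^\vee$.
\end{proof}

The point of (2) is that having finite rank is a property that makes no reference to $A$. It is therefore preserved by $M$, although $M$ need not commute with $A$.

\section{Opposite root subgroups act locally finitely}
\label{sec:levi}

For a section $B$, let $\cO(B)$ be the algebra of restrictions to $B$ of the coefficients of representations of $B\rtimes A$. These are the functions on $B$ that are finite under $A$ and under translation. Note that $\cO(B)\cap\Hom(B)=(B^{\ab})^\vee$.

\begin{lemma}
\label{lem:dense}
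Let $\pi$ be a representation of $B\rtimes A$. The Zariski closure of $\pi(B)$ is connected and unipotent, and the image of each non-empty open subset of $B$ is dense in it.
\end{lemma}
\begin{proof}
Let $c$ contract $B$. Then $\pi(B)$ lies in the contraction group of the matrix $\pi(c)$, which is unipotent. Let $V\leq B$ be compact and open with $c(V)\leq V$, and let $\bV$ be the Zariski closure of $\pi(V)$. Conjugation by $\pi(c)$ maps $\bV$ into, and hence onto, itself. Thus $\pi(c^n(V))$ is dense in $\bV$ for every $n\in\ZZ$. For large $n$ this group lies in the identity component of $\bV$. The claims follow.
\end{proof}

By unipotence, $\cO(B)$ is the union of the spaces $\cO_j(B)$ of those functions that vanish on the $(j+1)$-st power of the augmentation ideal of the group algebra. Put
$$\Delta\psi(x,y)=\psi(xy)-\psi(x)-\psi(y)+\psi(1).$$
Then $\Delta$ maps $\cO_j(B)$ to $\cO_{j-1}(B)\otimes\cO_{j-1}(B)$, and its kernel on all functions is $\Omega+\Hom(B)$.

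\begin{proposition}
\label{prop:oneroot}
Let $Q$ be a closed $A$-stable subgroup of $N_\gamma$. Suppose that $Q$ acts by conjugation on a section $B$ whose roots lie strictly on one side of the line through $\gamma$. Then $Q\rtimes A$ preserves $\cO(B)$ and acts locally finitely on it.
\end{proposition}
\begin{proof}
Assume the claim for $\cO_{j-1}(B)$ and let $\psi\in\cO_j(B)$. Then $\Delta\psi\in E\otimes E$ for a finite-dimensional submodule $E$ of $\cO_{j-1}(B)$. The span $\cE$ of the $(Q\rtimes A)$-orbit of $\psi$ and of $\Hom(B)$ therefore contains $\Hom(B)$ with finite codimension. It suffices to show that $\psi$ lies in a finite-dimensional submodule of $\cE$. Indeed, the elements of that submodule will then be $A$-finite and, since $\Delta$ maps them to $E\otimes E$, finite under translation.

There is nothing more to do if $k=\mathbb{Q}_p$. In characteristic $p$, let $Y$ be the largest abelian quotient section of $B$ of exponent $p$. By \eqref{eq:comm}, $\Hom(B)$ has a finite chain of submodules whose factors are the spaces $\Hom(Y_\delta)$, with $Q$ acting trivially on them. Descending this chain reduces the problem to the following claim about subquotients $\cE'$ of $\cE$.

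\emph{If $\cE'$ has a submodule $\cH\cong\Hom(Y_\delta)$ of finite codimension, then each $A$-finite vector $v\in\cE'$ lies in a finite-dimensional submodule.}

(The coordinates on these subquotients are finite linear combinations of evaluations at points of $B$. All the expressions below are therefore continuous.) Argue by induction on the codimension, the claim being clear if that is zero. Let $c\in A$ contract $Y_\delta$, and choose a non-zero polynomial $q$ such that $q(c)$ annihilates $v$ and $\cE'/\cH$. By Lemma~\ref{lem:dual}, the kernel $F$ of $q(c)$ on $\cE'$ is finite-dimensional and $F+\cH=\cE'$. Put
$$F_1=\{w\in F\mid nw-w\in\cH\text{ for all }n\in Q\}.$$
This space is $A$-stable, and it is not contained in $\cH$ because $Q$ acts unipotently on $\cE'/\cH$. For $w\in F_1$, the function $(n,x)\mapsto(nw-w)(x)$ is an $A$-finite form on $Q^{\ab}\times Y_\delta$. By Proposition~\ref{prop:forms}(1), all the vectors $nw-w$ lie in the kernel $\cH_1$ of $q_1(c)$ on $\cH$, for some non-zero multiple $q_1$ of $q$. Thus $F_1+\cH_1$ is a finite-dimensional submodule. Since $q_1(c)$ identifies $\cH/\cH_1$ with $\cH$, the induction hypothesis applies to $\cE'/(F_1+\cH_1)$.
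\end{proof}

\begin{corollary}
\label{cor:extend}
Let $B$ be a closed $A$-stable subgroup of some $\con(c)$ and let $\psi\in\cO(B_\delta)$. Then $x\mapsto\psi(x_\delta)$ belongs to $\cO(B)$.
\end{corollary}
\begin{proof}
The group $B$ is obtained from $B_\delta$ by forming semidirect products with one adjacent root subgroup at a time, on the left or on the right. At each step the proposition shows that the extended function is finite under translation.
\end{proof}

Now fix a system $X$ and a root $\gamma$. The groups $X_\gamma$ and $X_{-\gamma}$ each act locally finitely on $\cO(B_\gamma^\pm)$, and it is to be shown that they do so jointly. The first step is to gain some control over $M$.

\begin{lemma}
\label{lem:factor}
Let $M'$ be $M$ or $M_\gamma$, and let $Y$ be a non-trivial abelian section of $B_\gamma^\pm$ stable under $L_\gamma$ and $M'$. Suppose that the root $\delta$ of $Y$ nearest to $\gamma$ satisfies $Y_\delta\leq[Y,L_\gamma]$. Then $Y_\delta\leq[Y,X_\gamma]$, and $Y_\delta$ has a quotient $Z$, irreducible under $M'\rtimes A$, with the following properties.
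\begin{enumerate}
\item There is a non-zero, continuous, $(M'\rtimes A)$-equivariant, biadditive map $\mu:Z_1\times Z_2\to Z$. Here $Z_1$ and $Z_2$ are irreducible abelian sections of $X_\gamma$ and of some $X_\varepsilon$, and $\delta$ is strictly between $\gamma$ and $\varepsilon$.
\item $Z^\vee$ is stable under $M'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:comm}, $\delta$ is not a root of $[Y,X_{-\gamma}]$, and so $Y_\delta\leq[Y,X_\gamma]$. Put $Y^0=Y$ and $Y^{j+1}=[Y^j,X_\gamma]$. This series reaches $0$. Let $j\geq1$ be greatest with $Y_\delta\leq Y^j$, and let $Z$ be an irreducible quotient of $(Y^j/Y^{j+1})_\delta$. The commutator induces a non-zero biadditive map $X_\gamma^{\ab}\times Y^{j-1}\to Z$. Choose a minimal pair of closed stable subgroups on which it is non-zero. It then factors through irreducible quotients $Z_1$ and $Z_2$ of these. Since $M'$ preserves root subgroups, $Z_2$ has a single root, and (1) follows from \eqref{eq:comm}.

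Let $\varphi\in Z^\vee$ and $m\in M'$. The form $\varphi\circ\mu$ has finite rank by Proposition~\ref{prop:forms}(1). Hence so has $(\varphi\circ m)\circ\mu=\varphi\circ\mu\circ(m\times m)$, which is then $A$-finite by Proposition~\ref{prop:forms}(2). Composition with $\mu$ is injective on $\Hom(Z)$, because $Z$ is irreducible. Therefore $\varphi\circ m$ is $A$-finite.
\end{proof}

In this situation $Z^\vee$ is regarded as a subspace of $Y^\vee$, by means of $Y\to Y_\delta\to Z$.

\begin{proposition}
\label{prop:irreducible}
Let $Y$ be an abelian section of $B_\gamma^\pm$ that is irreducible under $L_\gamma\rtimes A$. Then $L_\gamma\rtimes A$ preserves $Y^\vee$ and acts locally finitely on it.
\end{proposition}
\begin{proof}
It may be supposed that $k$ has characteristic $p$, that $Y$ has exponent $p$, and that $[Y,L_\gamma]=Y$. Let $c\in A$ contract $Y$.

\emph{Step 1: there is a non-zero finite-dimensional submodule.}
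By Lemma~\ref{lem:factor}, there is a non-zero $\varphi\in Y^\vee$ with $\varphi\circ M_\gamma\subseteq Y^\vee$. By Proposition~\ref{prop:oneroot} and \eqref{eq:gauss}, $\varphi\circ l\in Y^\vee$ for all $l$ in a compact open subgroup of $L_\gamma$. For $\psi\in Y^\vee$, let $d(\psi)$ be the degree of the minimal polynomial in $c$ that annihilates $\psi$. The sets $\{l\mid d(\varphi\circ l)\leq n\}$ are closed, being defined by the vanishing of determinants. By Baire's theorem one of them has interior. After replacing $\varphi$ by a translate, there are thus an integer $n$ and an open subgroup $L'\leq L_\gamma$ such that
$$d(\varphi\circ l)\leq n\quad\text{for all }l\in L'.$$

Put $V_\pm=L'\cap X_{\pm\gamma}$, and let $D_j$ be the span of the functions
$$\varphi_w=\varphi\circ(x_1y_1\cdots x_jy_j),\qquad w=(x_1,y_1,\dots,x_j,y_j)\in(V_+\times V_-)^j.$$
By Proposition~\ref{prop:oneroot}, $D_j$ is finite-dimensional, and $\varphi_w$ depends polynomially on the matrices of the $x_i$ and $y_i$ in certain representations of $X_{\pm\gamma}\rtimes A$. By Lemma~\ref{lem:dense}, polynomial functions of this kind on $(V_+\times V_-)^j$ form an integral domain.

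Let $q$ be the monic polynomial of least degree such that $q(c)$ annihilates $D_j$. For each zero $\lambda$ of $q$, let $q_\lambda$ be obtained by deleting one linear factor vanishing at $\lambda$. None of the maps $w\mapsto q_\lambda(c)\varphi_w$ vanishes identically, and so there is a single $w$ at which none vanishes. For this $w$ we have $\deg q=d(\varphi_w)\leq n$. By Lemma~\ref{lem:dual}, the dimensions of the increasing spaces $D_j$ are bounded. Their union is thus finite-dimensional and stable under $V_\pm$. By Proposition~\ref{prop:oneroot} and Lemma~\ref{lem:dense} it is stable under $X_{\pm\gamma}$, and by continuity under $L_\gamma$. Its $A$-span is the required submodule $D$.

\emph{Step 2: a contraction commutes with $L_\gamma$.}
Let $\mathcal R$ be the ring of endomorphisms of $Y$ generated by $L_\gamma$, $A$ and $\Fp((c))$. Its submodules in $Y$ are closed, being $\Fp((c))$-subspaces, and so $Y$ is a faithful simple $\mathcal R$-module. The space $D$ is stable under $\mathcal R$, by continuity, and it separates the points of $Y$, by irreducibility. Hence $\mathcal R$ embeds in a matrix ring over $\Omega$ and satisfies a polynomial identity. By Kaplansky's theorem \cite{Kap}, the primitive ring $\mathcal R$ is finite-dimensional over its centre $C$, which is a field. In particular, $1=\sum_{i\geq1}z_ic^i$ for finitely many $z_i\in C$.

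The $z_i$ are commuting $\Fp((c))$-linear maps. The equation shows that one of them has an eigenvalue of absolute value greater than $1$. Its inverse $z$ then contracts a non-zero subspace of $Y$. That subspace is an $\mathcal R$-submodule, and so $z$ contracts $Y$. By Lemma~\ref{lem:dual}, $Y^\vee$ is the union of the finite-dimensional kernels of the polynomials in $z$. These are stable under $L_\gamma\rtimes A$.
\end{proof}

\begin{theorem}
\label{thm:levi}
Let $B$ be an $L_\gamma$-stable section of $B_\gamma^\pm$. Then $L_\gamma\rtimes A$ preserves $\cO(B)$ and acts locally finitely on it.
\end{theorem}
\begin{proof}
By continuity it suffices to treat the abstract group $\Gamma$ generated by $X_\gamma$, $X_{-\gamma}$ and $A$. Consider a $\Gamma$-module $\cE$ that is locally finite under each of $X_{\pm\gamma}\rtimes A$, and suppose that a submodule $\cE'$ and the quotient $\cE/\cE'$ are locally finite under $\Gamma$. Then so is $\cE$. To see this, let $F\leq\cE$ be a finite-dimensional subspace whose image in $\cE/\cE'$ is a submodule. The spans of $F$ under $X_{\pm\gamma}\rtimes A$ lie in $F+F'$ for some finite-dimensional submodule $F'\leq\cE'$, and $F+F'$ is a submodule.

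Propositions~\ref{prop:oneroot} and~\ref{prop:irreducible}, with induction on the length of a composition series, now show that $\Gamma$ is locally finite on $(B^{\ab})^\vee$. Since $\Delta$ embeds $\cO_j(B)/(\Omega+(B^{\ab})^\vee)$ in $\cO_{j-1}(B)\otimes\cO_{j-1}(B)$, induction on $j$ completes the proof.
\end{proof}

\section{Multiplication is rational near the identity}
\label{sec:rational}

The system $X$ and the field $k$ remain fixed. Put $\Lambda_\gamma=L_\gamma M_X$. This is a closed subgroup stable under $A$ and $M$.

\begin{definition}
A function on $\Lambda_\gamma$ is \emph{admissible} if each of its $M$-conjugates is a coefficient of a representation of $\Lambda_\gamma\rtimes A$. Let $\cA_\gamma\subseteq\cO(X_\gamma)$ consist of the restrictions to $X_\gamma$ of the admissible functions. Let $\cA_0$ consist of those functions on $M_X$ that extend to an admissible function on $\Lambda_\gamma$ for every $\gamma$.
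\end{definition}

The admissible functions form an algebra that is stable under translation, inversion, $A$ and $M$. Each is a coefficient of a representation of $\Lambda_\gamma\rtimes A$ all of whose coefficients are admissible. It follows that, for $\cA=\cA_\gamma$ or $\cA_0$ and $\psi\in\cA$, the function $\psi(xy^{-1})$ belongs to $\cA\otimes\cA$.

\begin{lemma}
\label{lem:coeff}
Let $\psi\in\cA_\delta$.
\begin{enumerate}
\item Let $\gamma\neq\pm\delta$, and let $B$ be whichever of $B_\gamma^\pm$ lies on the side of $\delta$. The functions $l\mapsto\psi((lxl^{-1})_\delta)$ on $\Lambda_\gamma$, for $x\in B$, are admissible and have finite-dimensional span.
\item The function $\psi(mxm^{-1})$ on $M_X\times X_\delta$ belongs to $\cA_0\otimes\cA_\delta$.
\item For $\alpha,\beta$ as in Lemma~\ref{lem:rotate}(b), the function $\psi([x,y]_\delta)$ on $X_\alpha\times X_\beta$ belongs to $\cA_\alpha\otimes\cA_\beta$.
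\end{enumerate}
\end{lemma}
\begin{proof}
(1) Since $M_X\leq\Lambda_\delta$, the function $\psi$ is finite under conjugation by $M_X\rtimes A$. So therefore is its extension to $B$, which lies in $\cO(B)$ by Corollary~\ref{cor:extend}. By Theorem~\ref{thm:levi}, the extension generates a representation of $\Lambda_\gamma\rtimes A$, and the given functions are coefficients of it. Their $M$-conjugates arise in the same way from the $M$-conjugates of $\psi$, which are also in $\cA_\delta$.

(2) The function has finite rank, and it lies in $\cA_\delta$ for fixed $m$. For fixed $x$ it extends to an admissible function on $\Lambda_\gamma$: by (1) if $\gamma\neq\pm\delta$, and by the formula $\psi(lxl^{-1})$ if $\gamma=\pm\delta$.

(3) It may be supposed that $\delta$ is strictly between $\alpha$ and $\beta$. The element $[x,y]$ has the same $\delta$-component as $xyx^{-1}=[x,y]y$ and as $yx^{-1}y^{-1}=x^{-1}[x,y]$. Apply (1) with $\gamma=\alpha$ and with $\gamma=\beta$.
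\end{proof}

Elements of the algebras $\cA_\rho$ and $\cA_0$ will be called \emph{coordinates}. They are regarded as functions on $S(X)$ by taking components.

\begin{proposition}
\label{prop:rational}
Let $f$ be a coordinate and $w$ a word in $x_1^{\pm1},\dots,x_n^{\pm1}$. Near the identity in $S(X)^n$, the function $f(w)$ is a quotient of polynomials in coordinates of $x_1,\dots,x_n$, with non-vanishing denominator.
\end{proposition}
\begin{proof}
Call the germ of such a quotient \emph{regular}. Let $\cC_\rho$ consist of the germs $x$ from $S(X)^n$ to $X_\rho$ such that $\psi\circ x$ is regular for every $\psi\in\cA_\rho$. Define $\cC_0$ likewise, using $M_X$ and $\cA_0$. These are groups, and it suffices to check the hypotheses of Lemma~\ref{lem:rotate}. Hypotheses (a) and (b) follow from Lemma~\ref{lem:coeff}.

For (c), let $x\in\cC_\gamma$ and $y\in\cC_{-\gamma}$. By \eqref{eq:gauss}, $xy=y'mx'$ for germs $y'$, $m$ and $x'$ with values in $X_{-\gamma}$, $M_\gamma$ and $X_\gamma$. Let $\pi$ be a representation of $\Lambda_\gamma\rtimes A$ with admissible coefficients. Decompose its space according to the absolute values of the eigenvalues of $\pi(c)$, where $\gamma(c)>0$. Then $\pi(X_\gamma)$ and $\pi(X_{-\gamma})$ are block unitriangular on opposite sides of the diagonal. The group $\pi(M_X)$, being compact and normalized by $\pi(c)$, is block diagonal. Hence $\pi(y')$, $\pi(m)$ and $\pi(x')$ are obtained from $\pi(x)\pi(y)$ by Gaussian elimination, and their entries are regular. Every element of $\cA_{\pm\gamma}$ and of $\cA_0$ is a coefficient of some such $\pi$.
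\end{proof}

The part of $X$ that the coordinates do not see is defined next.

\begin{definition}
\label{def:kernel}
Put
$$R_\gamma=\{l\in L_\gamma\mid\psi(l)=\psi(1)\text{ for all admissible }\psi\}\quad\text{and}\quad X'_\gamma=R_\gamma\cap N_\gamma.$$
\end{definition}

The group $R_\gamma=R_{-\gamma}$ is closed, normal in $\Lambda_\gamma$, and stable under $A$ and $M$. By Lemma~\ref{lem:coeff}(3), for $\alpha,\beta$ as there, $x\in X_\alpha$ and $y\in X_\beta$,
\begin{equation}
\label{eq:normal}
[x,y]_\delta\in X'_\delta\ \text{ if }x\in X'_\alpha\text{ or }y\in X'_\beta.
\end{equation}
Hence $X'$ is a system.

\begin{theorem}
\label{thm:weil}
Let $U$ be a sufficiently small compact open subgroup of $G$ and put $W=S(X)\cap U$. Then there are a connected algebraic group $\bG$ over a finite extension $K$ of $k$, and a continuous homomorphism $\theta:W\to\bG(K)$, such that:
\begin{enumerate}
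\item each non-empty open subset of $W$ has Zariski dense image;
\item $\ker\theta\subseteq X'_{\rho_1}\cdots X'_{\rho_{2r}}M_X$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:chain}, there is a finite set $F$ of coordinates such that, if $f(w)=f(1)$ for all $f\in F$, then $w_\rho\in X'_\rho$ for all $\rho$. Apply Proposition~\ref{prop:rational} to the functions
$$f(x_1^{\pm1}x_2^{\pm1}x_3^{\pm1}x_4^{\pm1}),\qquad f\in F.$$
The finitely many coordinates that occur are coefficients of one representation $\pi_\rho$ of $X_\rho\rtimes A$ for each $\rho$, and of one representation $\pi_0$ of $M_X$. Let $\bV_\rho$ be the Zariski closure of $\pi_\rho(X_\rho)$. Let $\bV_0$ be the smallest of the closures of the images under $\pi_0$ of open subgroups of $M_X$. The product $\bV$ of these connected groups is irreducible. For small $U$, the representations define a continuous map $W\to\bV(\Omega)$ under which every non-empty open set has dense image, by Lemma~\ref{lem:dense}, and the rational formulas hold on all of $W^4$. Elements of the field $\cK=\Omega(\bV)$ may thus be regarded as functions defined on dense open subsets of $W$.

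Let $\cF\subseteq\cK$ be the field generated over $\Omega$ by the functions
$$h(x)=f(ux^{\pm1}v),\qquad f\in F,\ u,v\in W.$$
It is finitely generated, since $\cK$ is, and it is stable under translation and inversion. Write $\cF=\Omega(\bV')$. For a generator $h$, the function $h(xy)$ is rational on $\bV\times\bV$, and it lies in $\cF$ when either variable is fixed in $W$.

Now suppose that a rational function on an irreducible $\Omega$-variety, with coefficients in $\cK$, takes values in $\cF$ at a dense set of $\Omega$-points. Then it may be written with coefficients in $\cF$, because the coefficients of a numerator and denominator solve a system of homogeneous linear equations over $\cF$. Applying this remark to each variable in turn gives $h(xy)\in\Frac(\cF\otimes\cF)$.

Multiplication and inversion in $W$ therefore induce rational maps $\bV'\times\bV'\dashrightarrow\bV'$ and $\bV'\dashrightarrow\bV'$. By density they satisfy
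$$(xy)z=x(yz)\quad\text{and}\quad x^{-1}(xy)=y=(yx)x^{-1},$$
so that they define a birational group law. By Weil's theorem \cite{Weil}, see also \cite{ER}, every birational group law is birationally equivalent to that of an algebraic group. We obtain a connected algebraic group $\bG$ with function field $\cF$, defined over a finite extension $K$ of $k$. We also obtain a continuous map $\theta_0:W_0\to\bG(K)$, where $W_0$ is dense and open in $W$, such that $\theta_0(xy)=\theta_0(x)\theta_0(y)$ whenever $x,y,xy\in W_0$.

For $w\in W$ put $\theta(w)=\theta_0(wx)\theta_0(x)^{-1}$, where $x,wx\in W_0$. If $z$, $wz$ and $x^{-1}z$ are in $W_0$, then $x$ and $z$ give the same value. Any two choices of $x$ may be compared with a common $z$, and so $\theta$ is well defined. It is a continuous homomorphism extending $\theta_0$, and (1) holds. If $\theta(w)=1$, then for $f\in F$ we have $f(wx)=f(x)$ for a dense set of $x$. Hence $f(w)=f(1)$, which gives (2).
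\end{proof}

\section{The kernel is solvable}
\label{sec:kernel}

It has yet to be shown that there are any non-constant admissible functions.

\begin{lemma}
\label{lem:detect}
Let $X$ be a system and let $Y$ be as in Lemma~\ref{lem:factor}, with $M'=M$. Then, for some choice of $k$, there is $\varphi\in Y^\vee$ that is not fixed by $X_\gamma$ and for which all the functions $l\mapsto\varphi(lyl^{-1})$, $y\in Y$, are admissible on $\Lambda_\gamma$.
\end{lemma}
\begin{proof}
Let $Z$, $Z_1$ and $Z_2$ be as in Lemma~\ref{lem:factor}. Since $Z$ is irreducible, it has prime exponent or is a $\mathbb{Q}_p$-vector space. Choose $k$ such that $Z^\vee\neq0$. A non-zero $\varphi\in Z^\vee$ does not vanish on $[Y,X_\gamma]$, and so is not fixed by $X_\gamma$.

It suffices to show that $M_X$ acts locally finitely on $Z^\vee$. For then, by Theorem~\ref{thm:levi}, each element of $Z^\vee$ generates a representation of $\Lambda_\gamma\rtimes A$, and this applies to every $M$-conjugate of $\varphi$. Since $M_X$ is the product of the groups $M_\beta$, each of these may be treated separately. It may be supposed that $k$ has characteristic $p$.

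Let $Z'$ be an abelian section of some $X_\varepsilon$, irreducible under $M\rtimes A$, and let $\beta\neq\pm\varepsilon$. We claim that $M_\beta$ preserves $Z'^\vee$ and acts locally finitely on it. Take a composition series of $B_\beta^\pm$ with operators $L_\beta$, $M$ and $A$. By irreducibility, $Z'$ is an equivariant subquotient of one of its factors $Y'$. If $L_\beta$ acts trivially on $Y'$, the claim is clear. Otherwise $Y'=[Y',L_\beta]$ is nilpotent by Lemma~\ref{lem:nilp}, and hence is abelian and irreducible. The claim then follows from Theorem~\ref{thm:levi} and Lemma~\ref{lem:dual}(3).

For $\beta\neq\pm\delta$, apply the claim to $Z$. For $\beta=\pm\delta$, apply it to $Z_1$ and $Z_2$, and note that composition with $\mu$ embeds $Z^\vee$ in $Z_1^\vee\otimes Z_2^\vee$.
\end{proof}

\begin{corollary}
\label{cor:proper}
Suppose that $X_\gamma$ and $X_\alpha$ do not commute for some $\alpha\neq\pm\gamma$. Then $X'\neq X$ for some choice of $k$.
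\end{corollary}
\begin{proof}
Let $B$ be the closed subgroup generated by the $L_\gamma$-conjugates of $X_\alpha$. It has a root other than $\alpha$. After replacing $\gamma$ by $-\gamma$ if necessary, its root $\delta$ nearest to $\gamma$ differs from $\alpha$. The projection $B\to B_\delta$ annihilates $X_\alpha$, and so $[B,L_\gamma]$ has dense image. Thus $B_\delta$ is nilpotent, by Lemma~\ref{lem:nilp}, and $\delta$ is a root of $Y=B^{\ab}$. The quotient $Y/[Y,L_\gamma]$ has no root other than $\alpha$. Lemma~\ref{lem:detect} therefore applies, and gives an admissible function that is not constant on $X_\gamma$.
\end{proof}

Write $X_+=X_{\rho_1}\cdots X_{\rho_r}$ and $X_-=X_{\rho_{r+1}}\cdots X_{\rho_{2r}}$.

\begin{proposition}
\label{prop:solvable}
Let $X$ be a system for which $X_+M_X$, $X_-$ and all the groups $L_\gamma$ are nilpotent. Then $S(X)\cap U$ is solvable for all sufficiently small $U$.
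\end{proposition}
\begin{proof}
The hypothesis passes to smaller systems, and so Lemma~\ref{lem:chain} permits an induction. If $X_\alpha$ and $X_\gamma$ commute whenever $\alpha\neq\pm\gamma$, then the groups $L_\gamma$ generate a nilpotent group that contains $S(X)$. Otherwise choose $k$ with $X'\neq X$, and let $\theta:W\to\bG(K)$ be as in Theorem~\ref{thm:weil}. For small $U$ normalized by $M$, the group $S(X')\cap U$ is solvable by induction, and it is normalized by the nilpotent group $M_X$. Hence $\ker\theta$ has a solvable open subgroup.

It remains to see that $\bG$ is solvable. The quotient of $\bG$ by its centre is linear \cite{Ros}. If $\bG$ were not solvable, it would thus have a non-trivial semisimple quotient, with $n$ positive roots say. The images of $W\cap X_+M_X$ and $W\cap X_-$ would be nilpotent subgroups with Zariski dense product. A connected nilpotent subgroup is the direct product of a torus $\mathbf T$ and a unipotent subgroup of the centralizer of $\mathbf T$. That centralizer is a Levi subgroup with at most $n-\dim\mathbf T$ positive roots, and so the nilpotent subgroup has dimension at most $n$. This is a contradiction, since the semisimple group has dimension greater than $2n$.
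\end{proof}

\begin{theorem}
\label{thm:linear}
Let $G$ be locally prime. Then $G$ has a non-trivial compact locally normal subgroup that is isomorphic to a Zariski dense compact subgroup of a connected adjoint semisimple group over a local field.
\end{theorem}
\begin{proof}
Work with the system $N$. Let $U$ denote a small compact open subgroup normalized by $M$. The groups $N_\rho\cap U$ generate a subgroup whose normalizer contains them and $M$, and so is open. By local primeness,
\begin{equation}
\label{eq:faithful}
\text{only the identity centralizes all the groups }N_\rho\cap U.
\end{equation}
Similarly, let $a\neq1$ lie in $\ker\gamma$. The groups $B_\gamma^\pm$ are the groups $\con(a^{\pm1})$. They generate a non-discrete subgroup, which is locally normal by Theorem~\ref{thm:cell}. Hence $L_\gamma$ acts faithfully on $B_\gamma^+\times B_\gamma^-$.

\emph{Step 1: the kernels are locally normal.}
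Let $\Sigma$ be a non-empty set of fields $k$. Let $R^\Sigma_\gamma$ be the intersection, over $k\in\Sigma$, of the groups $R_\gamma$ of Definition~\ref{def:kernel}. Put
$$J_\gamma=R^\Sigma_\gamma\cap N_\gamma,\qquad J_0=\prod_\gamma(R^\Sigma_\gamma\cap M),\qquad S^\Sigma=J_{\rho_1}\cdots J_{\rho_{2r}}J_0.$$
Then $J$ is a system with $M_J\leq J_0$. By Lemma~\ref{lem:rotate}, the germs with values in $S^\Sigma$ form a group. That group is normalized by germs with values in $M$. It is also normalized by germs with values in $N_\beta$, as may be checked on its generators. For $J_\alpha$ with $\alpha\neq\pm\beta$, use \eqref{eq:normal}. For $J_{\pm\beta}$, use \eqref{eq:gauss} in the normal subgroup $R^\Sigma_\beta$ of $L_\beta$. For $J_0$, note that $R^\Sigma_\gamma\cap M$ acts trivially on $N_\beta/J_\beta$: by normality if $\gamma=\pm\beta$, and by Lemma~\ref{lem:coeff}(1) otherwise. It follows that $S^\Sigma\cap U$ is a closed normal subgroup of $U$ when $U$ is small.

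\emph{Step 2: $J$ is trivial when $\Sigma$ consists of all the fields $k$.}
Take composition series of $B_\gamma^\pm$ with operators $L_\gamma$, $M$ and $A$, and let $Y$ be a factor on which $L_\gamma$ acts non-trivially. As before, $Y=[Y,L_\gamma]$ is abelian and irreducible. The function $\varphi$ of Lemma~\ref{lem:detect} is fixed by $R^\Sigma_\gamma$, and so are its conjugates under the operators. These conjugates separate the points of $Y$. Thus $R^\Sigma_\gamma$ acts trivially on every factor of both series. Since it acts faithfully on $B_\gamma^+\times B_\gamma^-$, it is nilpotent.

The groups $J_\pm$ are generated by the subnormal nilpotent subgroups $J_\rho$, and are therefore nilpotent by Lemma~\ref{lem:nilp}. The group $R^\Sigma_\gamma\cap M$ acts nilpotently on each $M$-stable abelian section of $J_\delta$. For $\delta\neq\pm\gamma$ this holds because it acts trivially on the composition factors, and for $\delta=\pm\gamma$ because $R^\Sigma_\gamma$ is nilpotent. The lower central factors of $J_+$ are direct sums of such sections. Hence $J_+(R^\Sigma_\gamma\cap M)$ is nilpotent and, by Fitting's theorem, so is $J_+J_0$.

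Proposition~\ref{prop:solvable} now applies to $J$. Since $J_0$ is nilpotent and normalizes $S(J)\cap U$, the locally normal subgroup $S^\Sigma\cap U$ is solvable for small $U$. It is therefore trivial. As $J_\rho$ is a contraction group, $J_\rho=1$ for every $\rho$.

\emph{Step 3: one field suffices.}
By Step 2 and Lemma~\ref{lem:chain}, there are finitely many fields $k$ such that the intersection of the groups $S^{\{k\}}\cap U$ is contained in $M$. A subgroup of $M$ normalized by $N_\rho\cap U$ commutes with $N_\rho\cap U$, because $M\cap N_\rho=1$. By \eqref{eq:faithful}, the intersection is trivial. Local primeness then implies that $S^{\{k\}}\cap U=1$ for a single $k$.

For this $k$, Theorem~\ref{thm:weil} gives a homomorphism $\theta:W\to\bG(K)$ with $W=S(N)\cap U$ and $\ker\theta\leq M$. By the same argument, $\theta$ is injective. The group $W$ is non-trivial, and it is locally normal because it contains each $N_\rho\cap U$ and is normalized by $M$. By Zariski density, the inverse image of the largest solvable normal subgroup of $\bG$ is the largest solvable normal subgroup of $W$. That subgroup is locally normal in $G$, and hence trivial. Thus $W$ embeds in the adjoint semisimple quotient of $\bG$.
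\end{proof}

\section{The group is algebraic}
\label{sec:end}

The following results about algebraic groups over non-archimedean local fields will be used. In the last three, $\bS$ is absolutely simple and simply connected over $E$.
\begin{enumerate}
\item[(A)] Let $W$ be a compact Zariski dense subgroup of a product of absolutely simple adjoint groups over a local field. Then $[W,W]$ is isomorphic to the quotient, by a finite subgroup, of a compact open subgroup of a finite product $\prod_j\bS_j(E_j)$. Here each $\bS_j$ is absolutely simple and simply connected over a local field $E_j$. See \cite[Theorem~0.2]{Pink}.
\item[(B)] A topological isomorphism between compact open subgroups of $\bS(E)$ extends to a unique automorphism of $\bS(E)$ that is algebraic over an automorphism of $E$. See \cite[Corollary~0.3]{Pink}.
\item[(C)] A closed normal subgroup of a compact open subgroup of $\bS(E)$ is central in $\bS(E)$ or open. See \cite{Riehm}.
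\item[(D)] Every proper open subgroup of $\bS(E)$ is compact. In particular, the normalizer of a compact open subgroup is compact. See \cite{Prasad}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $W$ be the subgroup given by Theorem~\ref{thm:linear}. After a finite extension of the field, (A) applies. The locally normal subgroup $[W,W]$ thus has an open subgroup $W_1\times\dots\times W_m$, with $m\geq1$, where $W_j$ is a compact open subgroup of $\bS_j(E_j)$ that meets the centre trivially. This product is again locally normal in $G$. By (C), its factors are directly indecomposable and have trivial centre, so that every automorphism of the product permutes them. The normalizer of $W_j$ is therefore closed and of finite index in an open subgroup, and hence is open. Since $G$ is locally prime, $m=1$.
\end{proof}

\begin{corollary}
\label{cor:simple}
Under the hypotheses of Theorem~\ref{thm:local}, suppose that $G$ is topologically simple. Then $G$ is isomorphic to the quotient of $\bS(E)$ by its centre, and $\bS$ has $E$-rank at least two.
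\end{corollary}
\begin{proof}
Let $W_1$ be as in the last proof and let $x\in G$. The subgroup $W_1\cap xW_1x^{-1}$ is locally normal and infinite. By (C), it is open in $W_1$ and in $xW_1x^{-1}$. By (B), conjugation thus defines a homomorphism $G\to\Aut(\bS(E))$, which is injective by local primeness. Let $G_1$ be the inverse image of the group of inner automorphisms. It is normal in $G$ and contains $W_1$.

Let $U$ be a compact open subgroup that contains and normalizes $W_1$. By (D), $W_1$ has finite index in $G_1\cap U$. Hence $G_1$ is closed, and so $G_1=G$ and $W_1$ is open. The group $G$ is now identified with an open subgroup of the quotient of $\bS(E)$ by its centre. It is not compact, and so it is the whole quotient, by (D).

Since $G$ is not compact, the rank is positive. If it were one, then $A$ would act on the Bruhat--Tits tree. In any action of $\ZZ^2$ on a tree, some non-trivial element fixes a vertex. That element would stabilize a compact open subgroup, contrary to hypothesis.
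\end{proof}

\begin{proof}[Proof of the main theorem]
Suppose that (1) holds. A group in $\mathscr S$ with non-trivial centralizer lattice has a non-closed contraction group \cite[\S1.8]{CRW}. The centralizer lattice of $G$ is therefore trivial, which means that the centralizer of each locally normal subgroup is discrete or open. Furthermore, no element of $G$ other than the identity has open centralizer \cite[Theorem~A]{CRW}. The centralizer of a non-trivial compact locally normal subgroup is thus discrete. Being also locally normal, it consists of elements with open centralizer, and so is trivial. Hence $G$ is locally prime, and Corollary~\ref{cor:simple} gives (2).

Suppose that (2) holds. Contraction groups are then images of unipotent radicals of parabolic subgroups, and so are closed \cite{Prasad}. Evaluate two independent cocharacters of a split torus at a uniformizer. Their values generate a subgroup $A\cong\ZZ^2$ in which each non-trivial element has a non-compact closed contraction group. Such an element normalizes no compact open subgroup.
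\end{proof}

\section{Examples}

The first two examples concern the hypotheses and the conclusion of the theorems. The third marks the limit of the method.

\begin{example}
Neretin's group of almost automorphisms of a regular tree belongs to $\mathscr S$ and is not linear. Two translations with disjoint supports in the boundary generate a subgroup of flat-rank two. Closedness of contraction groups therefore cannot be omitted from the main theorem.
\end{example}

\begin{example}
Let $E=\Fp((t))$ and $G=\mathrm{PSL}_3(E)\rtimes\Aut(E)$, and let $A$ consist of the diagonal matrices whose entries are powers of $t$. The hypotheses of Theorem~\ref{thm:local} hold. The locally normal subgroup that the theorem provides lies in $\mathrm{PSL}_3(E)$ and is not open. Here $M$ contains elements that act on the root subgroups semilinearly, through infinitely many field automorphisms. It preserves the spaces $N_\rho^\vee$ but does not act locally finitely on them. This is why $M$ is replaced by the smaller group $M_X$ in the definition of $S(X)$.
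\end{example}

\begin{example}
\label{ex:rankone}
Let $Y=Y'=\Fp((t))$, and let $c$ act on $Y$ as multiplication by $t$ and on $Y'$ as multiplication by $t^{-1}$. For every continuous additive function $\varphi$, the form $\varphi(xy)$ is invariant under $c$. It has finite rank only if the sequence $\varphi(t^n)$ satisfies a linear recurrence. Thus Proposition~\ref{prop:forms}(1) fails for opposite roots. In the proof above, the relation between $X_\gamma$ and $X_{-\gamma}$ is read off from their action on the remaining root subgroups. In rank one there are none, and a different idea will be needed.
\end{example}

\end{document}
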